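\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,url}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newenvironment{parts}{\begin{list}{}{\setlength{\labelwidth}{2em}%
  \setlength{\labelsep}{.5em}\setlength{\leftmargin}{2.5em}%
  \setlength{\itemsep}{2pt}}}{\end{list}}
\newcommand{\Part}[1]{\item[\upshape#1]}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Kbar}{{\bar K}}
\newcommand{\Ccal}{{\mathcal C}}
\newcommand{\Lcal}{{\mathcal L}}
\newcommand{\Ocal}{{\mathcal O}}
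\newcommand{\gm}{{\mathfrak m}}
\newcommand{\gn}{{\mathfrak n}}
\newcommand{\gp}{{\mathfrak p}}
\newcommand{\hhat}{{\hat h}}
\newcommand{\hplus}{h^{\scriptscriptstyle+}}
\newcommand{\bfh}{{\boldsymbol h}}
\newcommand{\bfhhat}{{\boldsymbol{\hat h}}}
\newcommand{\bfu}{{\boldsymbol u}}
\newcommand{\bfv}{{\boldsymbol v}}
\newcommand{\bfD}{{\boldsymbol D}}
\newcommand{\bfE}{{\boldsymbol E}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Canonical heights off the unit circle]
{Canonical heights for all Jordan blocks off the unit circle, and a gap
in the growth of heights along orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f:X\to X$ be an endomorphism of a normal projective variety over a
number field or a function field of characteristic~$0$. Kawaguchi and
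Silverman attached canonical heights to the Jordan blocks of~$f^*$ whose
eigenvalue satisfies $|\lambda|>1$. We construct them for every
$\lambda\ne0$ with $|\lambda|\ne1$, without assuming that $f$ is
invertible. On the unit circle they need not exist. The construction
rests on a sharp estimate: for surjective~$f$, the heights of two points
in one fiber of $f^n$ differ by~$O(n)$. It follows that backward orbits
have an arithmetic degree that is independent of the branch, and that
the preperiodic points of an amplified endomorphism have bounded height.
Over number fields we also prove a gap theorem for orbits of arithmetic
degree one: the height of $f^n(x)$ is bounded, or of order $\log n$, or
at least of order~$n$ for most~$n$. Both ends of the gap are attained.
\end{abstract}

\maketitle

\section*{Introduction}

Let $K$ be a number field or a function field of characteristic~$0$, let
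$X/K$ be a normal projective variety, and let $f:X\to X$ be a
$K$-morphism. Fix an ample height $h_X$ and put $\hplus_X=\max\{h_X,1\}$.
By a \emph{Jordan block with eigenvalue~$\lambda$} we mean divisors
$D_0,\dots,D_\ell\in\Div(X)\otimes\CC$ such that
\[
  f^*D_k\sim\lambda D_k+D_{k-1}\quad\text{for $0\le k\le\ell$, where $D_{-1}=0$.}
\]
Extending the construction of Call and Silverman~\cite{CS}, Kawaguchi
and Silverman \cite[Theorem~3]{KS} attached canonical heights to every
Jordan block with $|\lambda|>1$. They deduced \cite[Theorem~2]{KS} that
the \emph{arithmetic degree}
\[
  \alpha_f(x)=\lim_{n\to\infty}\hplus_X\bigl(f^n(x)\bigr)^{1/n}
\]
always exists, and that its values form a finite set of algebraic
integers.

Those theorems concern the eigenvalues of $f^*$ outside the unit circle.
Here we study the remaining ones. Our first result extends the
construction of canonical heights to the largest possible range
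of~$|\lambda|>0$.

\begin{theorem}
\label{thm:A}
Let $D_0,\dots,D_\ell$ be a Jordan block for $f$ whose eigenvalue
satisfies $\lambda\ne0$ and $|\lambda|\ne1$.
\begin{parts}
\Part{(a)}
Exactly one list of functions
$\hhat_{D_0},\dots,\hhat_{D_\ell}:X(\Kbar)\to\CC$ satisfies
\[
  \hhat_{D_k}=h_{D_k}+O(1)\qquad\text{and}\qquad
  \hhat_{D_k}\circ f=\lambda\hhat_{D_k}+\hhat_{D_{k-1}},
\]
where $\hhat_{D_{-1}}=0$.
\Part{(b)}
If $|\lambda|<1$ and $f$ is surjective, then for every choice of points
$z_n\in f^{-n}(x)$ we have
\[
  \hhat_{D_k}(x)=\lim_{n\to\infty}\sum_{i=0}^k\binom ni\lambda^{n-i}h_{D_{k-i}}(z_n).
\]
\end{parts}
For each root of unity $\lambda$ there is a Jordan block with
eigenvalue~$\lambda$ for which no functions as in~\textup{(a)} exist.
\end{theorem}

When $|\lambda|<1$, Tate's telescoping sum converges along each backward
orbit of~$x$. The difficulty is that a non-invertible map has many
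backward orbits. Functoriality of heights bounds the difference between
two points of $f^{-n}(x)$ only by a quantity of size at least
$|\lambda|^{-n}$, which is too large to show that the limits agree. We
prove that the difference grows at most linearly.

\begin{theorem}
\label{thm:B}
Suppose that $f$ is surjective, and let $D\in\Div(X)\otimes\CC$. There
is a constant $C$ such that for all $n\ge1$ and all $z,z'\in X(\Kbar)$,
\[
  f^n(z)=f^n(z')\quad\Longrightarrow\quad
  \bigl|h_D(z)-h_D(z')\bigr|\le Cn.
\]
In general $Cn$ cannot be replaced by $o(n)$.
\end{theorem}

We next sharpen the theorem on arithmetic degrees, both for orbits with
$\alpha_f(x)=1$ and for backward orbits. Call the orbit of $x$
\emph{unicursal} if there are integers $n_0\ge0$ and $r\ge1$ and a
morphism $\rho:\PP^1\to X$ such that
\begin{equation}
  \label{eqn:unicursal}
  f^{n_0+rk}(x)=\rho(k)\quad\text{for all integers $k\ge0$.}
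\end{equation}

\begin{theorem}
\label{thm:C}
Let $x\in X(\Kbar)$.
\begin{parts}
\Part{(a)}
If $K$ is a number field, then exactly one of the following holds.
\begin{parts}
\Part{(i)}
The orbit of $x$ is finite.
\Part{(ii)}
The orbit is infinite and unicursal, and
$\hplus_X\bigl(f^n(x)\bigr)\asymp\log n$.
\Part{(iii)}
We have $\hplus_X\bigl(f^n(x)\bigr)\ll n^\kappa$ for some~$\kappa$, and
for every $\eta>0$ there is a $c>0$ such that for all $m\ge0$ and
$N\ge1$,
\[
  \#\bigl\{m\le n<m+N:\hplus_X\bigl(f^n(x)\bigr)<cN\bigr\}\le\eta N.
\]
\Part{(iv)}
We have $\alpha_f(x)>1$ and
$\hplus_X\bigl(f^n(x)\bigr)\asymp n^t\alpha_f(x)^n$ for an integer
$t\ge0$.
\end{parts}
\Part{(b)}
If $f$ is surjective, then for every choice of $z_n\in f^{-n}(x)$ the
limit
\[
  \beta_f(x)=\lim_{n\to\infty}\hplus_X(z_n)^{1/n}
\]
exists, and it does not depend on the choice. The numbers $1/\beta_f(x)$
form a finite set of algebraic integers. If $\beta_f(x)>1$, then
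$\hplus_X(z_n)\asymp n^t\beta_f(x)^n$ for an integer $t\ge0$, uniformly
in the~$z_n$.
\end{parts}
\end{theorem}

Thus over a number field, if the Zariski closure of an orbit has
dimension at least two, then the mean height of any $N$ consecutive
iterates is~$\gg N$. The maps $t\mapsto t+1$ and $t\mapsto2t$ of $\PP^1$
show that the gap between (ii) and~(iii) cannot be widened.

The new canonical heights also extend a basic property of polarized
maps.

\begin{corollary}
\label{cor:D}
Suppose that $f$ is surjective, and let $L\in\Div(X)\otimes\RR$.
\begin{parts}
\Part{(a)}
If $f^*L-L$ is ample, then the preperiodic points of $f$ form a set of
bounded height. If $K$ is a number field, they are exactly the common
zeros of the canonical heights of Theorem~$\ref{thm:A}$.
\Part{(b)}
If $f^*L-L$ is big, then there is a nonempty Zariski open subset of $X$
on which the preperiodic points have bounded height.
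\end{parts}
\end{corollary}

The following remarks compare these statements with earlier work and
indicate their limits.

\begin{remark}
For an automorphism, the case $|\lambda|<1$ of Theorem~\ref{thm:A}
follows by applying \cite{KS} to~$f^{-1}$, as was done for surfaces by
Silverman~\cite{SilK3} and Kawaguchi~\cite{Kaw}. For abelian varieties
it follows from the N\'eron--Tate theory. We know of no earlier
construction for a general non-invertible map. Such maps do have small
eigenvalues. For example, the matrix
$\left(\begin{smallmatrix}3&1\\1&1\end{smallmatrix}\right)$ acts on the
square of an elliptic curve with degree~$4$, and $(2-\sqrt2)^2$ is an
eigenvalue of its action on divisor classes.
\end{remark}

\begin{remark}
The asymptotic in Theorem~\ref{thm:C}(a)(iv) is due to
Sano~\cite{Sano}. Matsuzawa~\cite{Mat} proved that $\alpha_f(x)$ exists
for generic orbits of rational maps, and Song, Xie and Yang~\cite{SXY}
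proved that for a dense orbit of a morphism it is a cohomological
Lyapunov multiplier. None of these results gives a rate of growth when
$\alpha_f(x)=1$. For that case, the general lower bounds known to us are
logarithmic; see Bell, Hu and Satriano~\cite{BHS}. What is new in
Theorem~\ref{thm:C}(a) is the linear lower bound, together with the
description of the exceptions. A version of it holds for every
endomorphism of a quasi-projective variety (Theorem~\ref{thm:gap}).
\end{remark}

\begin{remark}
The maps in Corollary~\ref{cor:D}(a) are the \emph{amplified}
endomorphisms of Krieger and Reschke~\cite{KR}. By a theorem of Xie,
recalled in \cite[Section~2.1]{SXY}, those in~(b) are the
cohomologically hyperbolic ones. Theorem~\ref{thm:B} is needed for the
points that are not periodic. Matsuzawa and Sano~\cite{MS} study the
corresponding boundedness questions for rational maps.
\end{remark}

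\begin{remark}
We do not prove the Kawaguchi--Silverman conjecture that $\alpha_f(x)$
is the dynamical degree of $f$ when the orbit of $x$ is dense; see
\cite{MatSurvey,MZ} for known cases. We do not know whether the height
in case~(iii) is always comparable to an integral power of~$n$. Nor do
we know whether Theorem~\ref{thm:A}(a) can fail at a point of the unit
circle that is not a root of unity.
\end{remark}

\begin{remark}
The proof of Theorem~\ref{thm:B} sets the compactness of
quasi-pluri\-sub\-harmonic functions against the Lipschitz constant
of~$f^n$, a familiar device in complex dynamics~\cite{DS}. At the
nonarchimedean places Izumi's inequality plays the role of compactness.
The gap theorem uses the determinant method of Bombieri and
Pila~\cite{BP} in the $p$-adic form of Heath-Brown~\cite{HB}, together
with Fel'dman's idea of replacing powers by binomial coefficients. The
congruences in Lemma~\ref{lem:padic} are a variant of the $p$-adic
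interpolation of orbits \cite{BGT,Poonen}. The conclusion is in the
spirit of the theorems of Hall~\cite{Hall} and Ruzsa~\cite{Ruzsa} on
slowly growing sequences that preserve congruences.
\end{remark}

Section~\ref{sec:notation} fixes notation and records a fact about
powers of a matrix. The inequality in Theorem~\ref{thm:B} is proved in
Section~\ref{sec:fibers}, and the canonical heights are constructed in
Section~\ref{sec:canonical}. Section~\ref{sec:examples} contains the two
examples showing that Theorems~\ref{thm:A} and~\ref{thm:B} are sharp. In
Section~\ref{sec:degrees} we deduce Theorem~\ref{thm:C}(b) and
Corollary~\ref{cor:D}. Section~\ref{sec:gap} proves the gap theorem and
completes the proof of Theorem~\ref{thm:C}(a).

\section{Definitions and notation}
\label{sec:notation}

We use the following notation.
\begin{parts}
\Part{$K$}
a number field, or the function field of a normal projective variety
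over a field of characteristic~$0$. We replace $K$ by a finite extension
whenever this is convenient.
\Part{$M_K$}
the standard set of places of $K$, as in \cite[Chapter~1]{BG}. Each is
archimedean or discrete.
\Part{$\CC_v$}
the completion of an algebraic closure of $K_v$. For archimedean $v$
this is $\CC$ with its usual absolute value.
\Part{$h$}
the absolute logarithmic Weil height on projective space.
\end{parts}
Varieties are geometrically integral and divisors are Cartier. We write
$a_n\asymp b_n$ if $a_n\ll b_n\ll a_n$ for large~$n$.

By \cite[Lemma~18]{KS}, the action of $f^*$ on $\Pic(X)$ is annihilated
by a monic polynomial with integer coefficients. So the iterated
pull-backs of a divisor class generate a finitely generated group, and
the eigenvalues of $f^*$ form a finite set of algebraic integers. If $f$
is surjective, then $f$ is finite, and $f^*$ has torsion kernel because
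$f_*f^*=\deg f$.

\begin{definition}
Let $g:X\to Y$ be a finite surjective morphism of degree~$e$ between
normal varieties, let $N$ be a line bundle on~$Y$, and let $s$ be a
section of~$g^*N$. The \emph{characteristic polynomial} of $s$ for the
extension of function fields has the form
\[
  T^e+b_1T^{e-1}+\dots+b_e\qquad\text{with $b_j\in H^0(Y,N^j)$.}
\]
Passing to a Galois closure shows that its roots at a point $y$ are the
values $s(z)$ for $z\in g^{-1}(y)$, each point being counted with a
positive multiplicity. We write $\Nm s=(-1)^eb_e$.
\end{definition}

\begin{definition}
For a vector $w$ over $\CC_v$ let $|w|=\max|w_i|$. The \emph{distance}
between two points of projective space is
\[
  \delta(w,w')=\frac{\max_{i,j}|w_iw_j'-w_jw_i'|}{|w|\,|w'|}\le2.
\]
\end{definition}

Suppose that $|w|=1$. If $|u|\le\frac12$, then $\delta(w,w+u)\le4|u|$.
Conversely, if $\delta(w,w')<1$, then $w'$ has a representative $w+u$
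with $|u|\le\delta(w,w')$. To see this, scale a largest coordinate of
$w'$ to agree with the corresponding coordinate of~$w$. Every morphism
between embedded projective varieties is Lipschitz for~$\delta$, since
$-\log\delta$ is a local height for the diagonal; see~\cite{SilDist}.

\begin{lemma}
\label{lem:matrix}
Let $\Lambda$ be an invertible complex matrix and let $\bfv\ne0$. Then
$\|\Lambda^n\bfv\|\asymp n^t|\lambda|^n$ for some eigenvalue $\lambda$
of $\Lambda$ and some integer $t\ge0$.
\end{lemma}
\begin{proof}
The component of $\Lambda^n\bfv$ in the generalized eigenspace
for~$\lambda$ is $\lambda^n$ times a vector-valued polynomial in~$n$.
The norm of a vector is comparable to the largest of the norms of its
components.
\end{proof}

\section{Heights on the fibers of an iterate}
\label{sec:fibers}

In this section $f$ is surjective and $d=\dim X\ge1$. Every divisor is a
linear combination of very ample ones, so it is enough to prove the
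inequality in Theorem~\ref{thm:B} for a very ample line bundle~$H$. We
embed $X$ using~$H$ and choose sections $s_0,\dots,s_d$ of $H$ with no
common zero. They define a finite surjective morphism
\[
  \pi:X\longrightarrow\PP^d,
\]
whose degree we denote by~$e$. We may assume that the Galois closure
$X'\to\PP^d$ of~$\pi$ and its automorphisms are defined over~$K$.

Fix $v\in M_K$. For a section $s$ of $H^m$ and $z\in X(\CC_v)$, put
\[
  \|s(z)\|=\frac{|s(z)|}{\max_i|s_i(z)|^m},\qquad
  \|s\|=\sup_{z\in X(\CC_v)}\|s(z)\|.
\]
The same notation is used for forms on~$\PP^d$. The norm of $s$
under~$\pi$ is a form of degree~$em$, and
\begin{equation}
  \label{eqn:norm}
  \|(\Nm s)(w)\|=\prod_{\pi(z)=w}\|s(z)\|,
\end{equation}
the points being counted with multiplicity. Throughout the section, $C$
stands for large constants that depend only on $X$, $f$, $H$, the chosen
coordinates, and~$v$.

We begin with three lemmas that do not involve~$f$.

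\begin{lemma}
\label{lem:izumi}
For all $m\ge1$ and all $s\in H^0(X,H^m)$ defined over~$K$,
\[
  \|\Nm s\|\ge C^{-m}\|s\|^e.
\]
\end{lemma}
\begin{proof}
We may assume that $s\ne0$. Suppose first that $v$ is archimedean. At
the cost of a factor $C^m$ we may use the Fubini--Study metric. Let
$\omega$ be the pull-back of its curvature form to a resolution
of~$X(\CC)$, and choose a K\"ahler form $\omega'\ge\omega$ there. The
function $m^{-1}\log\bigl(\|s(z)\|/\|s\|\bigr)$ is
$\omega'$-plurisubharmonic with supremum~$0$. On a connected compact
K\"ahler manifold such functions form a bounded subset of~$L^1$;
see~\cite{GZ}. Since $\int\omega^d=e$, formula~\eqref{eqn:norm} gives
\[
  \log\|\Nm s\|\ge\int\log\|s(z)\|\,\omega^d\ge e\log\|s\|-Cm.
\]

Now let $v$ be discrete, with complete valuation ring~$\Ocal_v$ and
uniformizer~$\varpi$. We use Izumi's inequality, in the form proved by
Rees~\cite{Rees}: if the completion of a Noetherian local ring is a
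domain, then the order function for its maximal ideal satisfies
\begin{equation}
  \label{eqn:izumi}
  \ord(uu')\le C(\ord u+\ord u'+1).
\end{equation}
Let $R$ be the integral closure of $\Ocal_v[s_0,\dots,s_d]$ in the
normal domain $\bigoplus_{m\ge0}H^0(X'_{K_v},H^m)$. It is a graded
normal domain, finite over $\Ocal_v[s_0,\dots,s_d]$, and $R_0=\Ocal_v$.
Its localization at $\gn=\varpi R+\bigoplus_{m>0}R_m$ is excellent and
normal, so the completion is a domain and \eqref{eqn:izumi} applies.

Scale $s$ so that it lies in $R_m$ but not in $\varpi R_m$. Then
$\|s\|\le1$, because $s$ is integral over $\Ocal_v[s_0,\dots,s_d]$. The
part of $\gn^{m+1}$ of degree~$m$ lies in~$\varpi R$, so $s$ and its
Galois conjugates have order at most~$m$. The form $\Nm s$ is a product
of $e$ such conjugates, and so \eqref{eqn:izumi} gives
$\ord(\Nm s)\le Cm$. Thus $\Nm s$ is not divisible by $\varpi^k$ when
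$k>Cm$. The sup norm of a form is the largest absolute value of its
coefficients, so $\|\Nm s\|\ge|\varpi|^{Cm}$.
\end{proof}

\begin{lemma}
\label{lem:forms}
Let $Q\ne0$ be a form of degree $k\ge1$ on $\PP^d(\CC_v)$, with zero
set~$Z$.
\begin{parts}
\Part{(a)}
Some point $w$ satisfies $\delta(w,Z)\ge1/(4k)$.
\Part{(b)}
Every point $w$ satisfies
$\|Q(w)\|\ge\bigl(\delta(w,Z)/10\bigr)^k\|Q\|$.
\end{parts}
\end{lemma}
\begin{proof}
(a)\enspace
Choose $w$ with $|w|=1$ and $|Q(w)|=\|Q\|$. It is enough to show that
$Q(w+u)\ne0$ for $|u|<1/(4k)$. If $v$ is nonarchimedean, then
$|Q(w+u)|=\|Q\|$ for all $|u|<1$. If $v$ is archimedean, then for
$|u|\le1/k$ we have $|Q(w+u)|\le(1+1/k)^k\|Q\|\le3\|Q\|$. The Schwarz
lemma then gives $|Q(w+u)-Q(w)|\le4k|u|\,\|Q\|$, which suffices.
\par\noindent(b)\enspace
Let $r=\delta(w,Z)>0$, and take vectors with $|w|=|w'|=1$. If $|t|<r/8$,
then $u=t(w'-w)$ satisfies $|u|<r/4\le\frac12$, so $\delta(w,w+u)<r$.
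Hence the polynomial $Q\bigl(w+t(w'-w)\bigr)$ has no root with
$|t|<r/8$. Factoring it and comparing its values at $1$ and~$0$ gives
\[
  |Q(w')|\le(1+8/r)^k|Q(w)|\le(10/r)^k|Q(w)|.\qedhere
\]
\end{proof}

\begin{lemma}
\label{lem:open}
For all $z\in X(\CC_v)$ and $w\in\PP^d(\CC_v)$ there is a point
$z'\in\pi^{-1}(w)$ such that
$\delta(z,z')^e\le C\,\delta\bigl(\pi(z),w\bigr)$.
\end{lemma}
\begin{proof}
Represent $z$ by a vector with $|z|=1$, and let $\ell_1,\dots,\ell_r$ be
the linear forms $z_iT_j-z_jT_i$, viewed as sections of~$H$. They vanish
at~$z$, they have norm at most~$C$, and
$\max_j\|\ell_j(z')\|\ge C^{-1}\delta(z,z')$ for every~$z'$.

Consider the sections $\sum_jt^j\ell_j$ for $t=1,\dots,er$. Any $r$ of
them determine the $\ell_j$ through one of finitely many invertible
matrices. After enlarging~$C$, it follows that at a given point $z'$ at
most $r-1$ of them have norm less than $C^{-1}\delta(z,z')$. The fiber
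$\pi^{-1}(w)$ has at most $e$ points, so one of these sections,
say~$\ell$, satisfies $\|\ell(z')\|\ge C^{-1}\delta(z,z')$ on the whole
fiber. On the other hand, $\Nm\ell$ is a form of degree~$e$ and bounded
norm that vanishes at~$\pi(z)$, so
$\|(\Nm\ell)(w)\|\le C\,\delta\bigl(\pi(z),w\bigr)$. The lemma now
follows from~\eqref{eqn:norm}.
\end{proof}

Together these lemmas show that any section is large on an entire fiber
of~$f^n$.

\begin{proposition}
\label{prop:goodfiber}
Let $m,n\ge1$, and let $s\in H^0(X,H^m)$ be nonzero and defined
over~$K$. There is a point $y\in X(\CC_v)$ such that
\[
  \log\|s(z)\|\ge\log\|s\|-Cm(n+\log m)
  \quad\text{for all $z\in f^{-n}(y)$.}
\]
\end{proposition}
\begin{proof}
Let $Z\subset\PP^d$ be the zero set of $Q=\Nm s$, and put
\[
  W=\pi^{-1}(Z),\qquad Z'=\pi\bigl(f^n(W)\bigr).
\]
If $CH-f^*H$ is nef, then so is $C^nH-(f^n)^*H$. Hence $Z'$ is a
hypersurface of degree at most
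$emH\cdot\bigl((f^n)^*H\bigr)^{d-1}\le C^nm$. By
Lemma~\ref{lem:forms}(a) we can choose $y$ with
$\delta\bigl(\pi(y),Z'\bigr)\ge C^{-n}m^{-1}$. For $z\in f^{-n}(y)$ we
obtain in turn
\begin{align*}
  \delta(z,W)&\ge C^{-n}m^{-1}
    &&\text{since $\pi\circ f^n$ is $C^n$-Lipschitz,}\\
  \delta\bigl(\pi(z),Z\bigr)&\ge C^{-n}m^{-e}
    &&\text{by Lemma~\ref{lem:open},}\\
  \bigl\|Q\bigl(\pi(z)\bigr)\bigr\|&\ge(C^{-n}m^{-e})^{em}\|s\|^e
    &&\text{by Lemmas~\ref{lem:forms}(b) and~\ref{lem:izumi}.}
\end{align*}
By~\eqref{eqn:norm}, the left-hand side of the last line is at most
$\|s(z)\|\,\|s\|^{e-1}$.
\end{proof}

\begin{proof}[Proof of the inequality in Theorem~$\ref{thm:B}$]
We first reduce to finitely many places. Let $\Gamma\subset\Pic(X)$ be
the group generated by the iterated pull-backs of~$H$. It is finitely
generated and $f^*$ has torsion kernel, so $a\Gamma\subset f^*\Gamma$
for some integer $a\ge1$. Choose generators $L_1=H,L_2,\dots$ of
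$\Gamma$ and $K$-isomorphisms
\begin{equation}
  \label{eqn:isos}
  L_i^{\otimes a}\cong f^*\Bigl(\bigotimes\nolimits_jL_j^{\otimes c_{ij}}\Bigr),
  \qquad c_{ij}\in\ZZ.
\end{equation}
Give $H$ the metrics defined above, and give the other $L_i$ the metrics
obtained by writing them as differences of very ample bundles. There is
a finite set $S\subset M_K$ outside of which the
isomorphisms~\eqref{eqn:isos} are isometries \cite[Section~2.7]{BG}.
Composing them, we obtain for each $n\ge1$ a metrized line bundle $N$
and a $K$-isomorphism
\begin{equation}
  \label{eqn:descent}
  H^k\cong(f^n)^*N,\qquad k=a^n,
\end{equation}
that is an isometry outside the same set~$S$.

For a point $y$ and a nonzero vector $\tau$ in the fiber of $N$ at~$y$,
the isomorphism~\eqref{eqn:descent} gives a vector $\tau_z$ in the fiber
of $H^k$ at each $z\in f^{-n}(y)$. We claim that for $v\in S$ and
$y\in X(\CC_v)$,
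\begin{equation}
  \label{eqn:local}
  \log\|\tau_z\|-\log\|\tau_{z'}\|\le Ckn
  \quad\text{for all $z,z'\in f^{-n}(y)$.}
\end{equation}
The claim implies the theorem. Indeed, take $h_H=h\circ\pi$. For
algebraic $z$ and~$\tau$, the number $k\,h_H(z)$ is the usual weighted
sum of $-\log\|\tau_z\|$ over the places of a field of definition. The
places not lying over $S$ contribute the same amount for $z$ as
for~$z'$, and the places over $S$ have bounded total weight.

To prove~\eqref{eqn:local}, let $q=(\deg f)^n$. View $s_i^k$ as a
section of $(f^n)^*N$, and let $b_{ij}\in H^0(X,N^j)$, for
$1\le j\le q$, be the coefficients of its characteristic polynomial
with respect to~$f^n$. These sections are defined over~$K$. Up to sign,
the numbers $b_{ij}(y)/\tau^j$ are the elementary symmetric functions of
the numbers $u_i(z)=s_i^k(z)/\tau_z$. By the definition of the metric,
$\max_i|u_i(z)|=1/\|\tau_z\|$. So if we put
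\[
  \mu=\max_{i,\;z\in f^{-n}(y)}|u_i(z)|,
\]
then
\[
  \min_{z\in f^{-n}(y)}\bigl\|\bigl((f^n)^*b_{ij}\bigr)(z)\bigr\|
  =\mu^{-j}\,\bigl|b_{ij}(y)/\tau^j\bigr|.
\]
This quantity has two properties.
\begin{parts}
\Part{(1)}
For all $y$, $i$ and $j$ it is at most $\binom qj\le q^j$.
\Part{(2)}
For each $y$ it is at least $2^{-j}$ for some pair $(i,j)$. This is
because a monic polynomial $T^q+\sum_j\beta_jT^{q-j}$ with
$|\beta_j|<(\mu/2)^j$ for all $j$ has no root of absolute value~$\mu$.
\end{parts}

Fix $y$, choose $(i,j)$ as in~(2), and let $s=(f^n)^*b_{ij}$. This is a
nonzero section of $H^m$, where $m=jk\le(a\deg f)^n$. We apply~(1) on
the fiber supplied by Proposition~\ref{prop:goodfiber}, which need not
be the fiber over~$y$. Since $\log m\le Cn$, we obtain
\[
  \log\|s\|\le j\log q+Cjkn.
\]
For $z,z'\in f^{-n}(y)$, property~(2) now gives
\[
  \log\frac{\|\tau_z\|}{\|\tau_{z'}\|}
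  =\frac1j\log\frac{\|s(z)\|}{\|s(z')\|}
  \le\log(2q)+Ckn.
\]
As $\log(2q)\le Cn$, this proves~\eqref{eqn:local}.
\end{proof}

\section{Canonical heights off the unit circle}
\label{sec:canonical}

We prove Theorem~\ref{thm:A}(a,b) in the following vector-valued form.
The statement in the introduction is the case in which $\Lambda$ is a
lower triangular Jordan matrix.

\begin{theorem}
\label{thm:vector}
Let $\Lambda$ be an invertible complex matrix with no eigenvalue of
absolute value~$1$. Let $\bfD$ be a column of divisors in
$\Div(X)\otimes\CC$ with $f^*\bfD\sim\Lambda\bfD$, and let $\bfh$ be a
column of associated Weil heights.
\begin{parts}
\Part{(a)}
There is a unique function $\bfhhat$ on $X(\Kbar)$ such that
\[
  \bfhhat=\bfh+O(1)\qquad\text{and}\qquad\bfhhat\circ f=\Lambda\bfhhat.
\]
\Part{(b)}
If $f$ is surjective and all eigenvalues of $\Lambda$ lie inside the
unit circle, then $\bfhhat(x)=\lim\Lambda^n\bfh(z_n)$ for every choice
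of $z_n\in f^{-n}(x)$.
\end{parts}
\end{theorem}
\begin{proof}
After a change of basis we may treat each Jordan block of $\Lambda$
separately. The blocks with $|\lambda|>1$ are covered by
\cite[Theorem~3]{KS}. So we assume that all eigenvalues lie inside the
unit circle, which means that $\|\Lambda^n\|$ decays exponentially.

Uniqueness is a special case of the following statement.
\begin{parts}
\Part{($*$)}
Let $g$ be an endomorphism of a projective scheme $Z$ over~$\Kbar$. A
bounded function $\bfu$ on $Z(\Kbar)$ with $\bfu\circ g=\Lambda\bfu$ is
zero.
\end{parts}
To prove it, note that the closed sets $g^r(Z)$ are constant for
large~$r$. A point $y$ of this stable image has a preimage $y_n$ under
every~$g^n$, so $\bfu(y)=\Lambda^n\bfu(y_n)\to0$. Hence
$\bfu=\Lambda^{-r}\bfu\circ g^r=0$.

For existence, suppose first that $f$ is surjective. The function
$\bfE=\bfh\circ f-\Lambda\bfh$ is bounded. Given $x$, choose points
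$y_0=x,y_1,y_2,\dots$ with $f(y_{n+1})=y_n$. Then
\[
  \Lambda^n\bfh(y_n)-\Lambda^{n+1}\bfh(y_{n+1})=\Lambda^n\bfE(y_{n+1}).
\]
So $\Lambda^n\bfh(y_n)$ converges to a vector $\bfhhat(x)$, and
$\bfhhat(x)-\bfh(x)$ is bounded independently of~$x$. For any other
points $z_n\in f^{-n}(x)$, Theorem~\ref{thm:B} gives
\[
  \bigl\|\Lambda^n\bfh(z_n)-\Lambda^n\bfh(y_n)\bigr\|
  \le Cn\|\Lambda^n\|\longrightarrow0.
\]
Thus $\bfhhat(x)$ is independent of all choices and is given by the
formula in~(b). Since $y_n\in f^{-(n+1)}\bigl(f(x)\bigr)$, that formula
yields
\[
  \bfhhat\bigl(f(x)\bigr)=\lim_{n\to\infty}\Lambda^{n+1}\bfh(y_n)
  =\Lambda\bfhhat(x).
\]

In general, choose $r$ so that $Y=f^r(X)$ satisfies $f(Y)=Y$. Then
$f|_Y$ lifts to a surjective endomorphism $\tilde f$ of the
normalization $\tilde Y$, and the previous case gives a canonical height
$\bfhhat_1$ for the pull-back of $\bfD$ to~$\tilde Y$. The scheme
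$Z=\tilde Y\times_Y\tilde Y$ is mapped to itself by
$\tilde f\times\tilde f$. The function $\bfhhat_1(y)-\bfhhat_1(y')$ is
bounded on~$Z$, so it vanishes by~($*$). Therefore $\bfhhat_1$ descends
to~$Y$, and $\bfhhat=\Lambda^{-r}\bfhhat_1\circ f^r$ has both properties
in~(a).
\end{proof}

\section{Two examples on the unit circle}
\label{section:examples}
\label{sec:examples}

The following examples prove the last assertions of
Theorems~\ref{thm:A} and~\ref{thm:B}.

\begin{example}
Let $\lambda^k=1$, let $X=(\PP^1)^k$ over~$\QQ$, and let
\[
  f(t_1,\dots,t_k)=(t_2,\dots,t_k,2t_1).
\]
If $H_j$ is the pull-back of a point under the $j$th projection, then
$D=\sum_j\lambda^{-j}H_j$ satisfies $f^*D\sim\lambda D$. The map $f^k$
doubles every coordinate, so for $x=(0,\dots,0,1)$ we have
\[
  h_D\bigl(f^{kn}(x)\bigr)=n\log2+O(1).
\]
A function with $\hhat\circ f=\lambda\hhat$ is constant on these points,
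so it cannot equal $h_D+O(1)$.
\end{example}

\begin{example}
We use the fact that torsion points on a universal vector extension have
unbounded height; compare~\cite{CL}. Let $E/\QQ$ be an elliptic curve
with good reduction at~$p$, and let
\[
  0\longrightarrow\GG_a\longrightarrow G\longrightarrow E\longrightarrow0
\]
be its universal vector extension, which extends over~$\ZZ_p$. Adding a
section $Z$ at infinity gives a ruled surface~$X$. Multiplication by $p$
extends to an endomorphism $f$ of $X$ with $f^*Z=Z$, and
$f^{-n}(0)=G[p^n]$ maps bijectively to~$E[p^n]$.

For $P\in E[p^n]$, choose a lift $\tilde P\in G(\bar\ZZ_p)$ and put
$\theta(P)=p^n\tilde P\in\bar\ZZ_p$. Modulo $p^n$ this is the reduction
of the Hodge--Tate homomorphism on the Tate module of~$E$, which is
nonzero~\cite{Col}. The elements of the Tate module at which that
homomorphism does not have maximal absolute value form a proper
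subgroup. So there is a $c>0$ such that, for large~$n$, at least half of
the points $P$ satisfy $|\theta(P)|_p\ge c$.

The torsion point above such a $P$ is $\tilde P-p^{-n}\theta(P)$, and
its $p$-adic local height with respect to $Z$ is at least
$n\log p-O(1)$. The local heights of the effective divisor $Z$ may be
taken nonnegative, and $G[p^n]$ is Galois stable. Hence the mean value
of $h_Z$ on $f^{-n}(0)$ is at least $\frac12n\log p-O(1)$. The same
fiber contains the point~$0$, so the bound in Theorem~\ref{thm:B} has
the right order.
\end{example}

\section{Applications to arithmetic degrees and preperiodic points}
\label{sec:degrees}

Let $V\subset\Pic(X)\otimes\CC$ be the span of the iterated pull-backs
of an ample class, and let $\kappa=\dim V$. Choose a basis of $V$ in
which the matrix $\Lambda$ of $f^*$ is in Jordan form, and let $\bfh$ be
the associated column of heights. Every height is $O(\hplus_X)$, and $V$
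contains an ample class, so
\begin{equation}
  \label{eqn:comparable}
  C^{-1}\hplus_X\le1+\|\bfh\|\le C\hplus_X.
\end{equation}
Write $\bfh=(\bfh_+,\bfh_0,\bfh_-)$ according as the eigenvalue lies
outside, on, or inside the unit circle, and let
$\Lambda_+,\Lambda_0,\Lambda_-$ be the corresponding blocks
of~$\Lambda$.

The matrices $\Lambda_0^j$ and $\Lambda_-^j$ have norm
$O(j^{\kappa-1})$. Iterating the relation
$\bfh\circ f=\Lambda\bfh+O(1)$ therefore gives, for all $y$ and all
$j\ge1$,
\begin{equation}
  \label{eqn:forward}
  \bigl\|\bfh_0\bigl(f^j(y)\bigr)\bigr\|+\bigl\|\bfh_-\bigl(f^j(y)\bigr)\bigr\|
  \le Cj^\kappa\,\hplus_X(y).
\end{equation}
In the same way, using $\Lambda_+^{-1}$ and $\Lambda_0^{-1}$, we have
\begin{equation}
  \label{eqn:backward}
  \|\bfh_+(y)\|+\|\bfh_0(y)\|\le Cj^\kappa\,\hplus_X\bigl(f^j(y)\bigr).
\end{equation}

The next lemma, whose first alternative is Sano's estimate~\cite{Sano},
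will be used in Section~\ref{sec:gap}.

\begin{lemma}
\label{lem:forward}
Let $x\in X(\Kbar)$ and $a_n=\hplus_X\bigl(f^n(x)\bigr)$. Either
$\alpha_f(x)>1$ and $a_n\asymp n^t\alpha_f(x)^n$ for an integer $t\ge0$,
or else
\begin{equation}
  \label{eqn:slow}
  a_{n+j}\le Cj^\kappa a_n\quad\text{for all $n\ge0$ and $j\ge1$.}
\end{equation}
\end{lemma}
\begin{proof}
We have $\bfh_+\bigl(f^n(x)\bigr)=\Lambda_+^n\bfhhat_+(x)+O(1)$. If
$\bfhhat_+(x)\ne0$, then the first alternative follows from
Lemma~\ref{lem:matrix}, \eqref{eqn:comparable} and~\eqref{eqn:forward}.
If $\bfhhat_+(x)=0$, then $\bfh_+$ is bounded on the orbit, and
\eqref{eqn:slow} follows from \eqref{eqn:comparable}
and~\eqref{eqn:forward} with $y=f^n(x)$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:C}$\textup{(b)}]
Since $f$ is surjective, $\Lambda_-$ is invertible, and
Theorem~\ref{thm:vector} provides a canonical height~$\bfhhat_-$. For
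every $z\in f^{-n}(x)$ we have
\[
  \bfh_-(z)=\Lambda_-^{-n}\bfhhat_-(x)+O(1).
\]
By~\eqref{eqn:backward}, the other coordinates of $\bfh(z)$ are
$O(n^\kappa)$, uniformly in~$z$. If $\bfhhat_-(x)=0$, then
\eqref{eqn:comparable} gives $\hplus_X(z)\ll n^\kappa$, so
$\beta_f(x)=1$. Otherwise Lemma~\ref{lem:matrix} gives
$\hplus_X(z)\asymp n^t|\lambda|^{-n}$ for an integer $t$ and an
eigenvalue $\lambda$ of $\Lambda_-$ that depend only on~$x$. In that
case $1/\beta_f(x)=(\lambda\bar\lambda)^{1/2}$ is one of finitely many
algebraic integers.
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{cor:D}$]
Let $U\subset\Pic(X)\otimes\RR$ be the span of the iterated pull-backs
of~$L$. Let $W\subset U$ be the largest $f^*$-stable subspace on which
$f^*$ has no eigenvalue of absolute value~$1$. Let $\mathcal A\subset U$
be the cone of ample classes in case~(a), and of big classes in
case~(b). This cone is open and convex, is mapped into itself by~$f^*$,
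and contains $A_0=f^*L-L$.

We claim that $W$ meets~$\mathcal A$. Suppose not, and consider the
linear forms $\ell$ on $U$ such that
\[
  \ell|_W=0,\qquad\ell|_{\mathcal A}\ge0,\qquad\ell(A_0)=1.
\]
They form a compact convex set, which is nonempty by the Hahn--Banach
theorem, and each of them is positive on~$\mathcal A$. By Brouwer's
theorem the map $\ell\mapsto\ell\circ f^*/\ell(f^*A_0)$ has a fixed
point~$\ell$. Its eigenvalue is positive, and it has absolute value~$1$
because $\ell$ vanishes on~$W$. So $\ell\circ f^*=\ell$, which gives the
contradiction $\ell(A_0)=0$.

Choose $A\in W\cap\mathcal A$, and apply Theorem~\ref{thm:vector} to a
basis of~$W$. If $f^m(x)=f^n(x)$ with $m\ne n$, then
$(\Lambda^m-\Lambda^n)\bfhhat(x)=0$, and so $\bfhhat(x)=0$. The same
argument applies to all of the canonical heights in
Theorem~\ref{thm:A}. It follows that $h_A$ is bounded on the set of
preperiodic points. This proves the first statement in~(a). It also
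proves~(b), because a big height dominates an ample height on a nonempty
open set. Finally, suppose that $A$ is ample and $\bfhhat(x)=0$. Then
the orbit of $x$ has bounded height, so over a number field it is finite
by Northcott's theorem.
\end{proof}

\section{A gap theorem for orbits of arithmetic degree one}
\label{sec:gap}

In this section $K$ is a number field, and $X\subset\PP^M$ is only
assumed to be quasi-projective. In the
definition~\eqref{eqn:unicursal} of a unicursal orbit, we allow $\rho$
to take values in the closure~$\bar X$.

\begin{theorem}
\label{thm:gap}
Let $f:X\to X$ be a $K$-morphism, and let $x\in X(K)$ be a point whose
orbit is not unicursal. Put $x_n=f^n(x)$ and $a_n=\max\{h(x_n),1\}$.
\begin{parts}
\Part{(a)}
There is a $c>0$ such that every interval of $N$ consecutive indices
contains an $n$ with $a_n\ge cN$.
\Part{(b)}
Suppose that \eqref{eqn:slow} holds. Then for every $\eta>0$ there is a
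$c>0$ such that every interval of $N$ consecutive indices contains at
most $\eta N$ values of $n$ with $a_n<cN$.
\end{parts}
\end{theorem}

We first make some reductions. Since $a_n\ge1$, any bounded range of $N$
can be handled by decreasing~$c$. So we may discard finitely many terms
of the orbit, and we may treat the residue classes modulo a fixed
integer one at a time. In other words, we may replace $f$ by an iterate
and $x$ by a later point of its orbit. This preserves the hypotheses.

We also need only consider intervals $[m,m+N)$ with $m\ge N$. For~(a),
pass to the second half of the interval. For~(b), cut the interval into
blocks of length $\lfloor\eta N\rfloor$, discard the first block and the
incomplete last one, and apply the result to the others. This replaces
$\eta$ by~$3\eta$.

We write $\Delta b(n)=b(n+1)-b(n)$. From now on $C$ denotes constants
depending only on $X$, $f$ and~$x$.

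\begin{lemma}
\label{lem:padic}
After the above reductions and a permutation of the coordinates, the
orbit lies in $\AA^M$, and there is a prime $\gp$ of $K$ with the
following property. If $u$ is a monomial in the affine coordinates and
$b(n)=u(x_n)$, then
\[
  \ord_\gp\Delta^kb(n)\ge k\quad\text{for all $n\ge k\ge0$.}
\]
\end{lemma}
\begin{proof}
For all but finitely many primes $\gp$, the map $f$ extends to an
endomorphism of a model $\mathcal X\subset\PP^M$ of $X$ over the local
ring at~$\gp$, and $x$ extends to a section. Fix such a prime. The orbit
is finite modulo~$\gp$, so we may assume that every $x_n$ reduces to the
same point~$\xi$, whose first homogeneous coordinate is nonzero. The
affine coordinates then belong to the local ring $(\Ocal,\gm)$ of
$\mathcal X$ at~$\xi$.

The map $f$ induces a local endomorphism $\sigma$ of $\Ocal$ that is the
identity on the residue field. The set $\gm/\gm^2$ is finite, so after
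passing to a further iterate we have $\sigma^2=\sigma$ on it. Then
$\sigma^2=\sigma$ on the whole graded ring $\bigoplus\gm^k/\gm^{k+1}$,
which means that $\sigma(\sigma-1)\gm^k\subset\gm^{k+1}$. Hence
$\sigma^n(\sigma-1)^ku\in\gm^k$ for $n\ge k$. The value of this function
at $x$ is $\Delta^kb(n)$.
\end{proof}

Now fix integers $m$, $N$ and a real number $T$ with
$1\le T\le N\le m$. Put
\[
  S=\{m\le n<m+N:a_n\le T\},\qquad\Lcal=1+\log(N/T),
\]
and, for a constant $C_1\ge6$ to be chosen,
\[
  A=\lceil C_1T\rceil,\qquad B=\lceil C_1\Lcal\rceil.
\]

\begin{lemma}
\label{lem:determinant}
If $C_1$ is large enough in terms of $K$ and~$\gp$, then for each affine
coordinate $\varphi$ there is a nonzero polynomial $P\in K[t,y]$ with
$\deg_tP<A$ and $\deg_yP<B$ such that
$P\bigl(n,\varphi(x_n)\bigr)=0$ for all $n\in S$.
\end{lemma}
\begin{proof}
Suppose not. Then the $J=AB$ sequences
\[
  b_{ij}(n)=\binom{n-m}{i}\varphi(x_n)^j,\qquad0\le i<A,\quad0\le j<B,
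\]
are linearly independent on~$S$. So their values at some $J$ indices in
$S$ have a determinant $\Theta\ne0$.

We first bound $\ord_\gp\Theta$ from below. For $m\le n<m+N$, Newton's
formula reads
\[
  b_{ij}(n)=\sum_{k=0}^{N-1}\binom{n-m}{k}\Delta^kb_{ij}(m).
\]
By the Leibniz rule for differences, $\Delta^kb_{ij}(m)$ vanishes for
$k<i$, and for $k\ge i$ it equals
$\binom ki\Delta^{k-i}b_{0j}(m+i)$. Since $k<N\le m$,
Lemma~\ref{lem:padic} gives $\ord_\gp\Delta^kb_{ij}(m)\ge k-A$. Each
term in the Cauchy--Binet expansion of $\Theta$ involves $J$ distinct
values of~$k$. Using $J\ge6A$, we find that
\[
  \ord_\gp\Theta\ge\sum_{k=0}^{J-1}(k-A)\ge\frac{J^2}4.
\]

Next we bound the height of~$\Theta$. For $i<A$ we have
\[
  \binom{n-m}{i}\le\frac{N^i}{i!}\le\Bigl(\frac NT\Bigr)^A\exp(T)\le\exp(A\Lcal).
\]
Thus $\Theta$ is a polynomial in $J$ numbers of height at most~$T$, of
degree less than $B$ in each, with integer coefficients whose absolute
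values have sum at most $J!\exp(JA\Lcal)$. Therefore
\[
  h(\Theta)\le J(\log J+A\Lcal+BT)\le J\Bigl(\log J+\frac{2J}{C_1}\Bigr).
\]
The product formula gives $\ord_\gp\Theta\le C_0h(\Theta)$, where $C_0$
depends only on $K$ and~$\gp$. Hence
\[
  \frac14\le C_0\Bigl(\frac{\log J}{J}+\frac2{C_1}\Bigr).
\]
Since $J\ge C_1^2$, this is false for large~$C_1$.
\end{proof}

We fix such a $C_1$ and put $R=B^M$. By a \emph{run} we mean a set of
$R+1$ consecutive integers contained in~$S$.

\begin{proposition}
\label{prop:runs}
There are at most $CT\Lcal^{3M}$ runs.
\end{proposition}
\begin{proof}
We mark at most $CAB^{2M}$ elements of $S$, in three stages, and then
show that every run contains a marked element. An integer lies in at
most $R+1$ runs, so this is enough.

Let $P_i(t,y_i)$ be the polynomial given by Lemma~\ref{lem:determinant}
for the $i$th coordinate. Divide each $P_i$ by its factors that involve
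only~$t$, and mark the roots of those factors, of which there are fewer
than~$MA$ in all. The locus $P_1=\dots=P_M=0$ in $\AA^1\times\AA^M$ now
has at most $B^M$ points in each fiber over~$\AA^1$, and its components
have dimension at least one. So it is a union of curves
dominating~$\AA^1$. Let $\Ccal_j$ be their smooth projective models
over~$\Kbar$, with the maps
\[
  t:\Ccal_j\longrightarrow\PP^1,\qquad
  \gamma_j:\Ccal_j\longrightarrow\PP^M,
\]
and let $e_j$ be the degree of $t$ on~$\Ccal_j$. The relation
$P_i(t,y_i)=0$ shows that the function $y_i$ has degree at most $Ae_j$
on~$\Ccal_j$. Writing $\deg\gamma_j$ for $\deg\gamma_j^*\Ocal(1)$, we
thus have
\begin{equation}
  \label{eqn:degrees}
  \sum\nolimits_je_j\le B^M,\qquad\deg\gamma_j\le MAe_j.
\end{equation}
For each unmarked $n\in S$, choose an index $j(n)$ and a point
$c_n\in\Ccal_{j(n)}$ lying over $(n,x_n)$.

In the second stage we mark $n$ if the image of $\gamma_{j(n)}$ is not
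contained in~$\bar X$. For such a curve, one of a fixed set of equations
for $\bar X$ vanishes at the points $c_n$ without vanishing identically.
By~\eqref{eqn:degrees} this marks at most $CAB^M$ elements. For each
index $j$ that is still in use, the image of $\gamma_j$ lies in $\bar X$
and meets~$X$. So $f\circ\gamma_j$ extends to a morphism
$\gamma_j':\Ccal_j\to\PP^M$. We have
$\deg\gamma_j'\le C\deg\gamma_j$, because $X$ is covered by finitely
many open sets on which $f$ is given by forms.

Write $j\to j'$ if there is a morphism $\psi:\Ccal_j\to\Ccal_{j'}$ such
that
\[
  t\circ\psi=t+1\qquad\text{and}\qquad\gamma_{j'}\circ\psi=\gamma_j'.
\]
In the third stage we mark $n$ if $n$ and $n+1$ are elements of $S$ that
survived the first two stages, but $j(n)\to j(n+1)$ fails.

To count these, fix $j$ and $j'$ for which $j\to j'$ fails. Consider the
normalization of the curve
\[
  \bigl\{(c,c')\in\Ccal_j\times\Ccal_{j'}:t(c')=t(c)+1\bigr\},
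\]
which has degree $e_{j'}$ over $\Ccal_j$ and degree $e_j$
over~$\Ccal_{j'}$. The maps $\gamma_j'(c)$ and $\gamma_{j'}(c')$ are
distinct on each of its components. Otherwise $(t+1,\gamma_j')$ would
map $\Ccal_j$ into the image of $(t,\gamma_{j'})$, whose normalization
is~$\Ccal_{j'}$, and we would have $j\to j'$. Two distinct maps from a
curve to $\PP^M$ agree only at the zeros of a nonzero $2\times2$ minor.
So these maps agree in at most
\[
  e_{j'}\deg\gamma_j'+e_j\deg\gamma_{j'}\le CAe_je_{j'}
\]
points. Every $n$ with $j(n)=j$ and $j(n+1)=j'$ gives such a point, lying
over $(c_n,c_{n+1})$. Summing over $j$ and $j'$ shows that the third
stage marks at most $CAB^{2M}$ elements.

Suppose that some run has no marked element. There are at most $R$
curves, so the run contains integers $n_0<n_0+r$ with
$j(n_0)=j(n_0+r)=j$. Composing the morphisms along the way gives
$\psi:\Ccal_j\to\Ccal_j$ with
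\[
  t\circ\psi=t+r,\qquad
  \gamma_j\circ\psi=f^r\circ\gamma_j\quad\text{on $\gamma_j^{-1}(X)$.}
\]
The first relation forces $\deg\psi=1$. So the finite set of branch
values of $t$ in $\AA^1$ is stable under translation by~$r$, and hence
is empty. The affine line is simply connected, so $t$ is an isomorphism.
The map $\rho=\gamma_j\circ t^{-1}$ satisfies $\rho(n_0)=x_{n_0}$, and
the second relation then gives $\rho(n_0+rk)=x_{n_0+rk}$ for all
$k\ge0$. Thus the orbit is unicursal, contrary to our assumption.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:gap}$]
Let $0<\eta\le1$. We take $T=\epsilon N$ for a small $\epsilon>0$, so
that $\Lcal=1+\log(1/\epsilon)$ and $R$ depend on $\epsilon$ but not on
$m$ or~$N$. By Proposition~\ref{prop:runs}, we can fix $\epsilon$ so
that there are at most $\eta N/2$ runs. We may assume that $N$ is so
large that $T\ge1$ and $R<\eta N/2$.
\par\noindent(a)\enspace
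If $S$ were the whole interval, there would be $N-R>N/2$ runs. So some
$n$ in the interval satisfies $a_n>\epsilon N$.
\par\noindent(b)\enspace
Let $c=\epsilon/(CR^\kappa)$, with $C\ge1$ as in~\eqref{eqn:slow}. Every
$n$ with $m\le n<m+N-R$ and $a_n<cN$ is the first element of a run.
Hence the interval contains at most $\eta N/2+R\le\eta N$ values of $n$
with $a_n<cN$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:C}$\textup{(a)}]
The growth conditions in the four cases exclude one another. We may
assume that $x\in X(K)$ has infinite orbit. Since any two ample heights
are comparable, we may also assume that $h_X$ comes from a projective
embedding.

If \eqref{eqn:unicursal} holds, then for $0\le i<r$ the morphism
$f^i\circ\rho$ is nonconstant, say of degree~$d_i$, and
\[
  h_X\bigl(f^{n_0+i+rk}(x)\bigr)=d_i\log k+O(1).
\]
This is case~(ii). If the orbit is not unicursal, then by
Lemma~\ref{lem:forward} either we are in case~(iv), or
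\eqref{eqn:slow} holds. In the latter event $a_n\ll n^\kappa$, and
Theorem~\ref{thm:gap}(b) gives case~(iii).
\end{proof}

\end{document}
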